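\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GF}{GF}

\title[Growth Rates of Covering Numbers]{Growth Rates of Matroids Excluding a Uniform Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

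\begin{abstract}
We prove Geelen's Growth Rate Conjecture. Let $a$ be a positive integer and let $\cM$ be a minor-closed class of matroids omitting some rank-$(a+1)$ uniform matroid. We show that the number of sets of rank at most $a$ needed to cover a rank-$r$ matroid in $\cM$ is $O(r)$, or is $O(r^2)$ and $\cM$ contains all graphic or all bicircular matroids, or is $O(q^r)$ and $\cM$ contains all $\GF(q)$-representable matroids. Each of these bounds has the correct order.
\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $a$, the \emph{$a$-covering number} $\tau_a(M)$ of a matroid $M$ is the least size of a family of sets of rank at most $a$ whose union is $E(M)$. Our main result is the following.

\begin{theorem}\label{main}
For every integer $a\ge 1$ and every minor-closed class $\cM$ of matroids, there is an integer $c$ for which one of the following holds, where $M$ ranges over the members of $\cM$ of positive rank:
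\begin{enumerate}
\item\label{m1} $\tau_a(M)\le c\,r(M)$;
\item\label{m2} $\tau_a(M)\le c\,r(M)^2$, and $\cM$ contains all graphic matroids or all bicircular matroids;
\item\label{m3} $\tau_a(M)\le c\,q^{r(M)}$ for a prime power $q$ such that $\cM$ contains all $\GF(q)$-representable matroids;
\item\label{m4} $\cM$ contains all rank-$(a+1)$ uniform matroids.
\end{enumerate}
\end{theorem}

This is the Growth Rate Conjecture of Geelen \cite{openprobs}. The case $a=1$ is the Growth Rate Theorem of Geelen, Kabell, Kung and Whittle \cite{gk,gkw,gw}; see \cite{nnr} for quantitative bounds in its linear case. For general $a$, Geelen and Nelson \cite{part1} separated polynomial from exponential growth, and Nelson \cite{part2} obtained the sharp exponential bound in (\ref{m3}). Their work leaves the bound $r(M)^c$, with $c$ depending on the class, in place of (\ref{m1}) and (\ref{m2}). We know of no later improvement on this.

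The bounds are best possible up to the value of $c$. We always have $\tau_a(M)\ge r(M)/a$, and the matroids named in (\ref{m2}) and (\ref{m3}) attain the stated orders of growth. In particular, a set of rank at most $a$ in the cycle matroid $M(K_t)$ or the bicircular matroid $B(K_t)$ meets at most $2a$ vertices, so both matroids have $a$-covering number of order $t^2$.

We obtain Theorem~\ref{main} by combining Nelson's theorem with the next two results.

\begin{theorem}\label{mainlin}
For all positive integers $a,b,t$ with $a<b$, there is an integer $c$ such that every matroid $M$ of positive rank with no $U_{a+1,b}$-, $M(K_t)$- or $B(K_t)$-minor satisfies $\tau_a(M)\le c\,r(M)$.
\end{theorem}

\begin{theorem}\label{mainquad}
For all positive integers $a,b,n$ with $a<b$, there is an integer $c$ such that every matroid $M$ of positive rank with no $U_{a+1,b}$-minor and no rank-$n$ projective geometry minor satisfies $\tau_a(M)\le c\,r(M)^2$.
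\end{theorem}

The proofs share a plan. We first show that elements can be added freely to very thick flats without creating an excluded minor. This lets us treat maximal thick flats much as points are treated when $a=1$. In a minimal counterexample these flats form many `triangles', and a lemma from learning theory controls how the triangles can be arranged. We use it to find a minor in which a dense hyperplane has a spanning complement, and then iterate. This last step is modelled on Mader's argument for clique minors in graphs \cite{mader}, and the reduction of the linear bound to finding a round minor follows Geelen and Whittle \cite{gw}.

\section{Preliminaries}

Our notation follows Oxley \cite{oxley}, with one exception: we keep the elements of $C$ in $M/C$ as loops, so that $M/C$ has ground set $E(M)$. All classes are taken to be closed under adding loops. We write $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$, and call $X$ and $Y$ \emph{skew} if this is zero. The rank and closure of a family of sets are those of its union. The class of matroids with no $U_{a+1,b}$-minor is denoted by $\cU(a,b)$.

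A nonempty set is \emph{round} if, whenever it is contained in the union of two flats, it is contained in one of them. A matroid is round if its ground set is, that is, if it has no two disjoint cocircuits. A round set remains round under contraction, and when elements of its closure are added to it. A set of rank $2$ is round if and only if it contains a triangle.

A matroid is \emph{framed} by a basis if each element is spanned by at most two elements of that basis. It is a \emph{framed clique} if, moreover, every two elements of the basis lie in a triangle. A \emph{frame matroid} is a restriction of a framed matroid; frame matroids form a minor-closed class. Both $M(K_t)$ and $B(K_t)$ have a framed clique of rank $t-3$ as a minor. If $M^+$ is an extension of $M$ by an element $e$, then the matroid $N=(M^+/e)|E(M)$ is an \emph{elementary projection} of $M$, and $M$ is an \emph{elementary lift} of $N$.

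We use four earlier theorems. The second part of the first is the case of two cocircuits in the main theorem of \cite{gkb}.

\begin{theorem}[Geelen and Kabell \cite{gkb}]\label{gkthm}
Let $1\le a<b$.
\begin{enumerate}
\item If $M\in\cU(a,b)$ has rank $a+1$, then $\tau_a(M)\le\binom{b-1}{a}$.
\item For each $t$, every round matroid in $\cU(a,b)$ of sufficiently large rank has an $M(K_t)$- or $B(K_t)$-minor.
\end{enumerate}
\end{theorem}

\begin{theorem}[Geelen and Nelson \cite{part1}]\label{polythm}
For all positive integers $a,b,n$ with $a<b$, there is an integer $m$ such that $\tau_a(M)\le r(M)^m$ whenever $M\in\cU(a,b)$ has rank at least $2$ and has no rank-$n$ projective geometry minor.
\end{theorem}

\begin{theorem}[Nelson \cite{part2}]\label{expthm}
Let $a\ge1$. If a minor-closed class $\cM$ satisfies neither (\ref{m3}) nor (\ref{m4}) of Theorem~\ref{main} for any $c$, then there is an integer $m$ such that $\tau_a(M)\le r(M)^m$ for all $M\in\cM$ of positive rank.
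\end{theorem}

\begin{theorem}[Geelen and Nelson \cite{spanning}]\label{structure}
For all $s,n\ge2$ there is an integer $p$ with the following property. If $M$ has a spanning framed clique restriction, no $U_{s,2s}$-minor and no rank-$n$ projective geometry minor, then a frame matroid can be obtained from $M$ by at most $p$ elementary lifts and projections.
\end{theorem}

If $g_1,\dotsc,g_m$ are added freely (by principal extensions) to sets $A_1,\dotsc,A_m\subseteq E(M)$ respectively, then, for $X\subseteq E(M)$ and $I\subseteq\{1,\dotsc,m\}$,
\begin{equation}\label{free}
r(X\cup\{g_i:i\in I\})=\min_{J\subseteq I}\Big(r\Big(X\cup\bigcup_{i\in J}A_i\Big)+|I-J|\Big).
\end{equation}
For a set $A$ of positive rank, let $M^A$ be the elementary projection obtained by adding an element freely to $A$ and contracting it. Thus
\begin{equation}\label{trunc}
r_{M^A}(X)=\min\big(r_M(X),\,r_M(X\cup A)-1\big),
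\end{equation}
and $M^A=M/A$ if $A$ has rank $1$.

\begin{lemma}\label{roundfacts}
Let $M$ be a matroid of rank $\rho\ge1$.
\begin{enumerate}
\item\label{r1} If $M$ has a round hyperplane with spanning complement, then $M$ is round.
\item\label{r2} Let $f_1,\dotsc,f_m$ be nonloops such that, for each $i$, there are two flats whose union contains $f_1,\dotsc,f_{i-1}$ but not $f_i$. Then $m<4^\rho$.
\item\label{r3} If $M$ is round, then it has a simple round spanning restriction with fewer than $4^\rho$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
In (\ref{r1}), if two proper flats cover $E(M)$, then one of them is the round hyperplane and the other contains its complement, which is impossible. In (\ref{r2}), colour each pair $i'<i$ according to which of the two flats for $i$ contains $f_{i'}$. A monochromatic set of indices gives an independent set, so Ramsey's theorem gives the bound. For (\ref{r3}), extend a sequence as in (\ref{r2}) for as long as possible. Its elements do not all lie in the union of two proper flats, so they form the required restriction.
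\end{proof}

\section{Thickness}

From now on we fix integers $1\le a<b$ and $n>a$, and set
\[d=2^{\max(b,4)^n},\qquad \Delta=d^{3a}.\]
Let $\cP$ be the class of matroids in $\cU(a,b)$ with no rank-$n$ projective geometry minor. For $1\le k\le n$, let $\cR_k$ be the class of matroids in $\cU(a,b)$ with no round minor of rank $k$. Projective geometries are round, so $\cR_k\subseteq\cP$. Constants implied by $O$, $\Omega$ and $\Theta$ may depend on $a,b,n$ and on the class under discussion. Any further dependence is shown by a subscript.

A nonempty set is \emph{thick} if, whenever it is contained in the union of at most $d$ flats, it is contained in one of them. This is essentially the notion of thickness used in \cite{part1,part2}. Sets of rank $1$ are thick, and thick sets are round. A thick set remains thick under extension and contraction, and when elements of its closure are added to it. By Theorem~\ref{gkthm}, thick sets in a member of $\cU(a,b)$ have rank at most $a$.

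Call a class $\cC\subseteq\cP$ \emph{saturated} if it is closed under taking minors and under adding an element freely to a thick set.

\begin{lemma}\label{saturated}
The classes $\cP$ and $\cR_1,\dotsc,\cR_n$ are saturated.
\end{lemma}
\begin{proof}
For $q\ge b$, the matroid $U_{a+1,b}$ is a restriction of $\PG(n-1,q)$. By this and Lemma~\ref{roundfacts}(\ref{r3}), each of the classes is defined by excluding simple matroids with at most $\log_2d$ elements.

Let $M^+$ be obtained from $M$ by adding $g$ freely to a thick set $A$, and let $(M^+/C)|Y$ be a simple matroid with $2^{|Y|}\le d$. It suffices to find a copy of it as a minor of $M$. There are at most $d$ sets $Z=(C\cup Y')-\{g\}$ with $Y'\subseteq Y$. Choose $e\in A$ outside all those flats $\cl_M(Z)$ that do not contain $A$. Then $r(Z\cup\{e\})=r(Z\cup\{g\})$ for every such $Z$. Replacing $g$ by $e$ therefore preserves the rank of every set $C\cup Y'$. As the minor is simple, the replacement does not make two of its elements coincide, and so gives the required copy.
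\end{proof}

A \emph{cell} of $M$ is a maximal thick set of positive rank, and a \emph{$j$-cell} is a cell of rank $j$. Cells are flats. If $r(M)>0$, then every thick set lies in a cell. A cell of $M$ contained in a set $X$ is also a cell of $M|X$. We write $\kappa(M)$ for the number of cells, so $\tau_a(M)\le\kappa(M)$ for every $M\in\cP$ of positive rank.

A family of sets is \emph{thin} if, for each $k$, every flat of rank $k$ contains at most $d^k$ of its members. In particular, a flat of rank at most $3a$ contains at most $\Delta$ members; we use this constantly. A thin family remains thin in an extension, and after contracting a set skew to its union.

\begin{lemma}\label{cells}
The cells of any $M\in\cP$ form a thin family. Moreover, $\kappa(M)$ is bounded on $\cP$ by a polynomial in $r(M)$.
\end{lemma}
\begin{proof}
A thick flat contains at most one cell. Any other flat of positive rank is the union of at most $d$ flats of smaller rank, and each cell that it contains lies in one of these. The first statement follows by induction.

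For the second, assume that $r(M)\ge2$, and let $t=r(M)^m$ with $m$ as in Theorem~\ref{polythm}. Add $at$ elements freely to each cell. The resulting matroid is in $\cP$, so is covered by at most $t$ flats of rank at most $a$. For each cell $A$, one of these flats contains $a$ of the elements added to $A$, and hence contains $A$. So $\kappa(M)\le d^at$.
\end{proof}

A \emph{$j$-triangle} is a set of three $j$-cells whose union has rank $j+1$. Any two of its members span the third. Its union is round, since of two flats covering it, one contains two of the cells. Two cells lie in at most $\Delta$ common $j$-triangles.

\section{Identifications}

A set $L$ \emph{identifies} sets $A$ and $B$ if $\cl(L\cup A)=\cl(L\cup B)$. In this section we bound the number of pairs that can be identified by sets of small rank.

Two tuples are \emph{$i$-neighbours} if they differ in coordinate $i$ and in no other. A \emph{pseudo-cube} is a nonempty finite set of tuples in which every member has an $i$-neighbour for every coordinate $i$. The next lemma, and its proof, are due to Pabbaraju \cite{pabbaraju}, who built on Hanneke, Meng, Moran and Shaeiri \cite{hmms}. The binary case goes back to Haussler, Littlestone and Warmuth \cite{hlw}.

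\begin{lemma}\label{cube}
Let $h\ge1$, and let $Y$ be a nonempty finite set of $m$-tuples, each of which has an $i$-neighbour in $Y$ for more than $2h$ values of $i$. Then the projection of $Y$ onto some $h+1$ coordinates contains a pseudo-cube.
\end{lemma}
\begin{proof}
Suppose not, and let $J$ be a set of $h+1$ coordinates. We can order the projection $Y_J$ so that each $z\in Y_J$ has, for some $i\in J$, no later $i$-neighbour. The indicator function of agreeing with $z$ on $J-\{i\}$ is $1$ at $z$ and $0$ at all later tuples. So these indicators span all real functions on $Y_J$.

The real functions on $Y$ are spanned by products of functions of one coordinate. Applying the previous paragraph repeatedly to $h+1$ factors of such a product, we find a basis of $\mathbb R^Y$ consisting of functions that each use at most $h$ coordinates. Let $n_i$ be the number of tuples with an $i$-neighbour in $Y$. The functions not using coordinate $i$ form a space of dimension at most $|Y|-n_i/2$, so at least $n_i/2$ basis functions use $i$. Hence $\sum_in_i\le2h|Y|$, a contradiction.
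\end{proof}

\begin{lemma}\label{private}
Let $\cK$ be a thin family of thick sets in a matroid $M\in\cP$. Let $L_1,\dotsc,L_m$ be sets of rank at most $a$, and let $O_i=\bigcup_{i'\ne i}L_{i'}$. Then only $O(|\cK|)$ pairs of members of $\cK$ are, for some $i$, identified by $L_i$ but not by $O_i$.
\end{lemma}
\begin{proof}
By Lemma~\ref{cells} we can fix $h$ so that $2^{h+1}>(h+2)^a\kappa(N)$ for all $N\in\cP$ of rank at most $a(h+2)$. Regard the pairs as the edges of a graph on $\cK$. It suffices to rule out a connected subgraph of minimum degree greater than $2h\Delta$. Suppose that there is one, with vertex set $\cK'$.

For $A\in\cK'$, let $y(A)$ be the tuple whose $i$th coordinate is $\cl(O_i\cup A)$. If an edge $AB$ arises from the index $i$, then $y(A)$ and $y(B)$ are $i$-neighbours, and $B\subseteq\cl(L_i\cup A)$. So each index accounts for at most $\Delta$ edges at $A$. By Lemma~\ref{cube}, the projection of $y(\cK')$ onto some set $J$ of $h+1$ coordinates contains a pseudo-cube.

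Each coordinate of a pseudo-cube takes at least two values, and fixing its value leaves a pseudo-cube on the other coordinates. We thus obtain a complete binary tree of height $h+1$ whose leaves are members of $\cK'$, with the following property. For each internal node there are $i\in J$ and distinct flats $W,W'$ such that $\cl(O_i\cup A)$ equals $W$ for all leaves $A$ below one child, and equals $W'$ for all leaves $A$ below the other.

Let $N$ be obtained by restricting $M$ to $\cl(\bigcup\cK'\cup L_1\cup\dotsb\cup L_m)$ and contracting $\bigcup_{i\notin J}L_i$. By connectivity, $L_1\cup\dotsb\cup L_m$ identifies all members of $\cK'$, so $r(N)\le a(h+2)$. Let $f(t,k)$ be the largest size of a family of leaves, all below one node of height $t$, that has rank at most $k$ in $N$.

At an internal node we may assume that $W'\not\subseteq W$. Then $W$ is a flat of $N$ containing all leaves below the first child and none below the second. If a family has leaves below both children, then its part below the first child has smaller rank than the whole. Hence $f(t,k)\le f(t-1,k)+f(t-1,k-1)$, where $f(0,k)\le 1$ and $f(t,-1)=0$. It follows that $f(t,k)\le(t+1)^k$. Every leaf is thick, so lies in a cell of $N$. Therefore $2^{h+1}\le(h+2)^a\kappa(N)$, a contradiction.
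\end{proof}

The sampling argument in the next proof is of the kind used for Haussler's packing lemma \cite{haussler}.

\begin{lemma}\label{sample}
Let $\cK$ be a thin family of thick sets in a matroid $M\in\cP$, and let $\cL$ be a family of sets of rank at most $a$. Let $G$ be a simple graph on $\cK$ in which the ends of each edge are identified by a member of $\cL$. For each integer $m\ge0$, we can partition $\cK$ into families of rank at most $a(m+1)$ so that $O(|\cK||\cL|/(m+1))$ edges join different parts.
\end{lemma}
\begin{proof}
Assume that $\cL$ is nonempty, and choose $L_0,\dotsc,L_m\in\cL$ uniformly and independently. Let $\mu$ be the expected number of edges whose ends are not identified by $L_1\cup\dotsb\cup L_m$. For each $i$, the expected number of edges whose ends are identified by $L_i$, but not by the union of the other $m$ sets, is at least $\mu/|\cL|$. No edge is counted for two values of $i$, so Lemma~\ref{private} gives $(m+1)\mu/|\cL|=O(|\cK|)$. Fix an outcome with at most $\mu$ unidentified edges, and partition $\cK$ according to the flat $\cl(A\cup L_1\cup\dotsb\cup L_m)$.
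\end{proof}

\begin{lemma}\label{triangles}
Let $\cA$ and $\cK$ be families of $j$-cells of a matroid $M\in\cP$, and let $\alpha\ge1$. If $|\cA'|\le\alpha\,r(\cA')$ for all $\cA'\subseteq\cA$, then there are $O(\alpha|\cK|)$ $j$-triangles $\{A,B,B'\}$ with $A\in\cA$ and $B,B'\in\cK$.
\end{lemma}
\begin{proof}
Add an element freely to each member of $\cA$. By (\ref{free}), any $t$ of the new elements have rank at least $t/\alpha$. By Edmonds' covering theorem (see \cite{oxley}), the new elements can be partitioned into $\lceil\alpha\rceil$ independent sets. Let $I=\{g_1,\dotsc,g_m\}$ be one of these sets, where $g_i$ was added to $A_i$. It suffices to show that there are $O(|\cK|)$ $j$-triangles $\{A_i,B,B'\}$ with $B,B'\in\cK$.

For a set $X$, let
\[T(X)=\{i: g_i\in\cl(X\cup\{g_1,\dotsc,g_{i-1}\})\}.\]
Then $|T(X)|=\sqcap(X,I)\le r(X)$, and $\{g_i:i\notin T(X)\}$ is independent in the contraction by $X$. At most $a\Delta|\cK|$ of our $j$-triangles have $i\in T(B)\cup T(B')$. Consider any other, and let $P$ be its closure. Since $P=\cl(B\cup\{g_i\})$, we have $T(P)\supseteq T(B)\cup\{i\}$ and $|T(P)|\le|T(B)|+1$. The same holds for $B'$, so $T(B)=T(B')$.

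Call this common set $T$. The element $g_i$ identifies $B$ and $B'$. The set $O=\{g_{i'}:i'\notin T\cup\{i\}\}$ does not, since otherwise $g_i\in P\subseteq\cl(B\cup O)$. For each $T$, apply Lemma~\ref{private} to the family $\{B\in\cK:T(B)=T\}$ and the sets $\{g_i\}$ with $i\notin T$. Summing over $T$ gives $O(|\cK|)$ pairs $\{B,B'\}$, each in at most $\Delta$ $j$-triangles.
\end{proof}

\section{Critical Matroids}\label{critical}

Let $\gamma\in\{1,2\}$. A saturated class is \emph{linear} (for $\gamma=1$) or \emph{quadratic} (for $\gamma=2$) if its members satisfy $\kappa(M)=O(r(M)^\gamma)$.

Suppose that a saturated class $\cC$ fails this bound. Let $j$ be largest such that the number of $j$-cells is not $O(r(M)^\gamma)$ on $\cC$. For $N\in\cC$, let $\Phi(N)$ be the sum of $\Delta^{r(A)-j}$ over all cells $A$ of rank at least $j$. Given a large number $\lambda$, a \emph{critical matroid} is a matroid $M\in\cC$ of least rank subject to
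\[\Phi(M)>\lambda\,r(M)^\gamma.\]
Whenever we work with a critical matroid $M$, we write $r=r(M)$. By Lemma~\ref{cells}, $r\to\infty$ as $\lambda\to\infty$. Implied constants never depend on $\lambda$, and we always take $\lambda$ sufficiently large after all other parameters have been fixed.

For $N\in\cC$, let $\Gamma(N)$ be the simple graph whose vertices are the cells of rank at least $j$, where distinct cells $A$ and $B$ are adjacent if there is a cell $L$ of rank greater than $j$ such that $\cl(L\cup A)=\cl(L\cup B)$ and this flat has rank $r(L)+1$. We choose one such $L$ as the \emph{label} of the edge.

\begin{lemma}\label{loss}
Let $A$ be a $j$-cell of $N\in\cC$. Each other cell of rank at least $j$ keeps its rank in $N^A$. Assign each of them to a cell of $N^A$ containing it, and let $\cB$ be the family assigned to a cell $F$. Then $|\cB|\le\Delta$, and one of the following holds:
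\begin{enumerate}
\item\label{l1} every member of $\cB$ has rank less than $r_{N^A}(F)$;
\item\label{l2} $\cB$ has just one member, and its rank is $r_{N^A}(F)$;
\item\label{l3} $r_{N^A}(F)=j$, $|\cB|\ge2$, and any two members of $\cB$ form a $j$-triangle with $A$;
\item\label{l4} some member of $\cB$ is adjacent to $A$ in $\Gamma(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
No other cell contains $A$, so the ranks are preserved by (\ref{trunc}). Since $r_N(F)\le a+1$, we have $|\cB|\le\Delta$. If (\ref{l1}) and (\ref{l2}) fail, then there are distinct $L,B\in\cB$ with $r(L)=r_{N^A}(F)$. For any such pair we have $r_{N^A}(L\cup B)=r(L)<r_N(L\cup B)$, so (\ref{trunc}) gives $r_N(L\cup B\cup A)=r(L)+1$. As $L$ contains neither $A$ nor $B$, it identifies them. This gives (\ref{l3}) if $r(L)=j$, and (\ref{l4}) otherwise.
\end{proof}

\begin{lemma}\label{crit}
A critical matroid $M$ has the following properties.
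\begin{enumerate}
\item\label{c1} Both $\Phi(M)$ and the number of $j$-cells of $M$ are $\Theta(\lambda r^\gamma)$.
\item\label{c2} If $N$ is a contraction-minor of $M$ and $\cK$ is a family of cells of $N$, each of rank at least $j$, then $|\cK|=O(\lambda\,r_N(\cK)^\gamma)$.
\item\label{c3} For each $j$-cell $A$, the number of $j$-triangles containing $A$ plus the degree of $A$ in $\Gamma(M)$ is $\Omega(\lambda r^{\gamma-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cells of rank greater than $j$ contribute $O(r^\gamma)$ to $\Phi(M)$, so the $j$-cells contribute at least half. Let $A$ be a $j$-cell. Since $M^A\in\cC$, we have $\Phi(M^A)\le\lambda(r-1)^\gamma$. Lemma~\ref{loss} gives $\Phi(M)\le1+\Delta\Phi(M^A)$, and (\ref{c1}) follows. If $r_N(\cK)<r$, then (\ref{c2}) follows from the minimality of $r$, applied to $N|\cl_N(\cK)$. Otherwise $N=M$, and it follows from (\ref{c1}).

Finally, $\Phi(M)-\Phi(M^A)>\lambda r^{\gamma-1}$. The cell $A$ contributes $1$ to this difference. In Lemma~\ref{loss}, a family of type (\ref{l1}) or (\ref{l2}) has total weight at most that of $F$, and any other family has weight $O(1)$. This gives (\ref{c3}).
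\end{proof}

\section{Spanning Cocircuits}

For a saturated class $\cC$, let $\partial\cC$ be the class of all restrictions of matroids $N|H$, where $N\in\cC$ and $H$ is a hyperplane of $N$ with spanning complement. This property of $H$ survives contracting an element of $H$, and adding an element freely to a subset of $H$. So $\partial\cC$ is saturated.

We also have $\partial\cR_{k+1}\subseteq\cR_k$ for $1\le k<n$. Indeed, if $N|H$ has a round minor of rank $k$, then we can contract a subset of $H$ to make $H$ a round set of rank $k$. By Lemma~\ref{roundfacts}(\ref{r1}), the resulting minor of $N$ is round of rank $k+1$.

\begin{lemma}\label{boundary}
Let $\cC$ be saturated, and let $H$ be a flat of $N\in\cC$. Let $\cK$ be a nonempty family of thick sets, none contained in $H$, that are all identified by $H$. There is a set $C\subseteq H$, skew to $\bigcup\cK$, such that $(N/C)|H$ belongs to $\partial\cC$ and has rank at most $r(\cK)$.
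\end{lemma}
\begin{proof}
Let $W$ be the common value of $\cl(H\cup B)$ for $B\in\cK$, and let $C$ be a basis of $H$ in $N/\bigcup\cK$. Then $\cK$ spans $N'=(N/C)|W$. Extend $H$ to a hyperplane $H'$ of $N'$. No $B\in\cK$ is contained in $H'$. Since $B$ is round and lies in $H'\cup\cl_{N'}(B-H')$, it is spanned by $B-H'$. Hence $W-H'$ is spanning in $N'$.
\end{proof}

\begin{lemma}\label{crossing}
Let $\cC$ be a saturated class such that $\kappa(M)=O(r(M)^\gamma)$ on $\partial\cC$. Let $H$ be a flat of $N\in\cC$, let $\cY$ be a family of $j$-cells of $N$, and let $\cK$ be a family of members of $\cY$ not contained in $H$. Then there are $O(|\cY|^{1-1/\gamma}|\cK|)$ $j$-triangles $\{A,B,B'\}\subseteq\cY$ with $A\subseteq H$ and $B,B'\in\cK$.
\end{lemma}
\begin{proof}
In any such $j$-triangle, $H$ identifies $B$ and $B'$. By partitioning $\cK$, we may therefore assume that $H$ identifies all its members. The cells $A$ that occur lie in $X=H\cap\cl(\cK)$, and $N|X\in\partial\cC$ by Lemma~\ref{boundary}. So any family $\cA'$ of them satisfies both $|\cA'|=O(r(\cA')^\gamma)$ and $|\cA'|\le|\cY|$. Hence $|\cA'|=O(|\cY|^{1-1/\gamma}r(\cA'))$, and Lemma~\ref{triangles} applies.
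\end{proof}

\section{Linear Density}

We prove by induction that the classes $\cR_1,\dotsc,\cR_n$ are linear. The members of $\cR_1$ have rank zero. Suppose for a contradiction that $\cR_k$ is linear and $\cC=\cR_{k+1}$ is not. Let $j$ and the critical matroid $M$ be as in Section~\ref{critical}, with $\gamma=1$. Note that $\partial\cC$ is linear. Lemmas~\ref{local}--\ref{jone} are proved under these assumptions.

The first lemma will be used to find dense graphs on $O(\lambda)$ vertices. A similar comparison of rank with the effect of a random sample was used by Dinur and Kaufman \cite{dk}.

\begin{lemma}\label{local}
Fix $\delta>0$, and let $N$ be a contraction-minor of $M$. Let $\cK$ be a family of at least $\delta\lambda r$ cells of $N$, each of rank at least $j$, and let $\cL$ be a family of cells of $N$. Suppose that each $B\in\cK$ has been given at least $\delta\lambda$ pairwise disjoint nonempty subsets of $\cL$, its \emph{blocks}, each of size at least $\delta|\cL|/r$.

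Then there are flats $H\subset W$ of $N$ such that the family $\cK'$ of members of $\cK$ contained in $W$ but not in $H$ is nonempty and has size $O(\lambda)$. Moreover, each $B\in\cK'$ satisfies $\cl(H\cup B)=W$ and has $\Omega_\delta(\lambda)$ blocks with a member contained in $H$.
\end{lemma}
\begin{proof}
Let $\rho=r_N(\cK)$. By Lemma~\ref{crit}(\ref{c2}), $|\cK|=O(\lambda\rho)$, so $\rho=\Omega_\delta(r)$. Select the members of $\cL$ independently, each with probability $\min(1,\rho/(8a|\cL|))$. Each block contains a selected member with probability $\Omega_\delta(1)$, and these events are independent for the blocks of a given $B$. Call $B$ \emph{poor} if fewer than half the expected number of them occur. By the Chernoff bound, this has probability $\exp(-\Omega_\delta(\lambda))$. Hence the expected total number of selected cells and poor cells is at most $\rho/(4a)$. Fix an outcome with at most this many, and let $F_0$ be the flat that they span, so $r_N(F_0)\le\rho/4$.

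While $F_i$ does not contain every member of $\cK$, let $F_{i+1}$ be minimal among the flats $\cl(F_i\cup B)$ with $B\in\cK$ and $B\not\subseteq F_i$. There are at least $3\rho/(4a)$ steps, so some step takes in only $O(\lambda)$ new members of $\cK$. Put $H=F_i$ and $W=F_{i+1}$ for that step. Each new member spans $W$ together with $H$, by minimality, and is not poor.
\end{proof}

By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{kst}, a simple graph with $O(\lambda)$ vertices and minimum degree $\Omega_\delta(\lambda)$ contains $K_{s,s}$ for any fixed $s$, once $\lambda$ is large.

\begin{lemma}\label{fewedges}
Fix $\eps>0$, and let $N$ be a contraction-minor of $M$. There is a set $\cZ$ of fewer than $\eps\lambda r$ vertices of $\Gamma(N)$ such that $O(\eps\lambda^2r)$ edges have an end outside $\cZ$.
\end{lemma}
\begin{proof}
Repeatedly delete vertices of degree less than $\eps\lambda$, and let $\cZ$ be the set that remains. As there are $O(\lambda r)$ vertices, the bound on the edges holds. Suppose that $|\cZ|\ge\eps\lambda r$.

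Let $\cL$ be the family of cells of $N$ of rank greater than $j$, so $|\cL|=O(r)$. The edges joining a given $B\in\cZ$ to $\cZ$ have at least $\eps\lambda/\Delta$ different labels. Use these labels as one-element blocks in Lemma~\ref{local}, with $\cK=\cZ$, to obtain $H$, $W$ and $\cK'$. If $B\in\cK'$ is joined to $B'\in\cZ$ by an edge whose label is contained in $H$, then $H$ identifies $B$ and $B'$, so $B'\in\cK'$. These edges therefore form a graph on $\cK'$ with minimum degree $\Omega_\eps(\lambda)$, which contains a large complete bipartite graph.

Fix a large integer $t$. By thinness, we can choose distinct $U_1,\dotsc,U_t$ on one side and $V_1,\dotsc,V_t$ on the other so that no $V_i$ is spanned by $U_1,\dotsc,U_t,V_1,\dotsc,V_{i-1}$. Apply Lemma~\ref{boundary} to these $2t$ cells to obtain $C$. The matroid $(N/C)|H$ has $O(t)$ cells. Each of the $t^2$ labels is thick in $N/C$, so each of the $t^2$ pairs is identified in $N/C$ by one of these cells.

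Consider one such cell $L$. Every $V_i$ that it identifies with some $U_{i'}$ lies in $\cl_{N/C}(L\cup U_1\cup\dotsb\cup U_t)$. Since $C$ is skew to the chosen cells, this happens for at most $a$ values of $i$, and for each of them there are at most $\Delta$ values of $i'$. Hence $t^2=O(t)$, a contradiction.
\end{proof}

Taking $N=M$ and $\eps$ small, and summing Lemma~\ref{crit}(\ref{c3}) over the $j$-cells outside $\cZ$, we see that
\begin{equation}\label{many}
M\text{ has }\Omega(\lambda^2r)\text{ $j$-triangles.}
\end{equation}
Any family of $\Omega(\lambda^2r)$ $j$-triangles can be \emph{cleaned} as follows. Repeatedly discard all the triangles through a cell that lies in fewer than a suitably small constant times $\lambda$ of them. At least half the triangles remain, and every cell still used lies in $\Omega(\lambda)$ of them. By Lemmas~\ref{triangles} and~\ref{crit}(\ref{c2}), a family $\cK$ of $j$-cells contains $O(\lambda|\cK|)$ $j$-triangles, so $\Omega(\lambda r)$ cells are still used.

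\begin{lemma}\label{jbig}
We do not have $j\ge2$.
\end{lemma}
\begin{proof}
Suppose that $j\ge2$. For a $j$-cell $A$, let $\cN(A)$ be the family of $j$-cells $B$ with $r(A\cup B)\le j+1$. We use two facts about $j$-cells.
\begin{enumerate}[(i)]
\item If $A,A'\in\cN(B)\cap\cN(D)$ and $r(A\cup A'\cup B\cup D)\ge j+3$, then $A'\in\cN(A)$.
\item If $B\in\cN(D)$ and $A\in\cN(B)-\cN(D)$, then $B\subseteq\cl(A\cup D)$.
\end{enumerate}
The first follows by submodularity, as $A\cup A'\cup B$ and $A\cup A'\cup D$ have rank at most $j+2$. The second holds because $r(A\cup D)\ge j+2\ge r(A\cup B\cup D)$.

\begin{claim}\label{link}
If $Z$ is a $j$-cell and $\cA\subseteq\cN(Z)$, then $|\cA|=O(r(\cA))$.
\end{claim}
\begin{proof}[Proof of claim:]
The members of $\cN(Z)$ have rank at most $1$ in $M/Z$, and a cell of a restriction of $M/Z$ contains at most $\Delta$ of them. Since $\cR_k$ is linear, it is enough to show that $(M/Z)|\bigcup\cN(Z)\in\cR_k$.

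If not, then there are an independent set $C$ of $M/Z$ and a family $\cB\subseteq\cN(Z)$ such that, in $M/(Z\cup C)$, each member of $\cB$ has rank $1$ and $\bigcup\cB$ is round of rank $k$. Apply the operation $N\mapsto N^Z$ to $M$ a total of $j-1$ times, and then contract $C$. The resulting matroid $M'$ is in $\cC$, and $M'/Z=M/(Z\cup C)$. By (\ref{trunc}), the set $Z$ has rank $1$ in $M'$, and each member of $\cB$ is a thick set of rank $2$ that spans $Z$. So $\bigcup\cB$ has rank $k+1$ in $M'$.

Suppose that two flats of $M'$ cover $\bigcup\cB$. Each member of $\cB$ lies in one of them. By roundness in $M'/Z$, the members lying in one of the two flats span $\bigcup\cB$ in $M'/Z$. They also span $Z$, so they span $\bigcup\cB$ in $M'$. Thus $\bigcup\cB$ is round in $M'$, contradicting $M'\in\cR_{k+1}$.
\end{proof}

Fix a small $\eps>0$. Call a $j$-cell $B$ \emph{pointed} if $|\cN(B)-\cN(D)|\le\eps\lambda$ for some $j$-cell $D\ne B$.

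\begin{claim}\label{pointed}
There are $O(\eps\lambda^2r)$ $j$-triangles with at least two pointed members.
\end{claim}
\begin{proof}[Proof of claim:]
Say that $A\in\cN(B)$ is \emph{close to} $B$ if $|\cN(B)-\cN(A)|\le2\eps\lambda$. Let $B$ be pointed, with $D$ as above. All but at most $\Delta$ members $A$ of $\cN(B)\cap\cN(D)$ satisfy $A\not\subseteq\cl(B\cup D)$. For such an $A$, by (i), $\cN(A)$ includes every member of $\cN(B)\cap\cN(D)$ that is not contained in $\cl(A\cup B\cup D)$. Hence all but at most $2\eps\lambda$ members of $\cN(B)$ are close to $B$.

Discard the $j$-triangles with a member $B$ such that $|\cN(B)|<10\eps\lambda$. Also discard those with a pointed member $B$ and another member that is not close to $B$. This removes $O(\eps\lambda^2r)$ triangles. If $\{A,B,B'\}$ remains and $B$ and $B'$ are pointed, then
\[
\frac{|\cN(A)\cap\cN(B)\cap\cN(B')|}{|\cN(B)\cup\cN(B')|}\ge\frac{|\cN(B)|-4\eps\lambda}{|\cN(B)|+2\eps\lambda}\ge\frac12.
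\]
Order the $j$-cells uniformly at random, and let $\pi(B)$ be the first member of $\cN(B)$. With probability at least $\frac12$, there is a cell $Z$ with $\pi(B)=\pi(B')=Z$ and $A\in\cN(Z)$. On the other hand, for any ordering and any $Z$, Lemma~\ref{triangles} and \ref{link} show that this holds for $O(|\pi^{-1}(Z)|)$ triangles. Summing over $Z$, only $O(\lambda r)$ of the remaining triangles have two pointed members.
\end{proof}

By (\ref{many}) and \ref{pointed}, we can fix $\eps$ so that $\Omega(\lambda^2r)$ $j$-triangles have at most one pointed member. Clean this family to obtain $\cT$, and let $\cK$ be the family of cells that $\cT$ uses.

Let $D\in\cK$. For each $T\in\cT$ containing $D$, choose a member $B\ne D$ of $T$ that is not pointed, and put $\cL_T=\cN(B)-\cN(D)$. Then $|\cL_T|>\eps\lambda$. By (ii), every $A\in\cL_T$ satisfies $\bigcup T\subseteq\cl(A\cup D)$, so a given $A$ belongs to at most $\Delta^2$ of these families. By Hall's theorem, the families $\cL_T$ have pairwise disjoint subsets of size $\lfloor\eps\lambda/\Delta^2\rfloor$. Take these as the blocks of $D$.

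Apply Lemma~\ref{local}, with $\cL$ the family of all $j$-cells, to obtain $H$, $W$ and $\cK'$. Each $D\in\cK'$ belongs to $\Omega(\lambda)$ triangles of $\cT$ that lie in $W$. Each of these has a second member in $\cK'$, as otherwise $H$ would contain $D$. So the graph on $\cK'$ in which two cells are adjacent when they lie in a common $j$-triangle has minimum degree $\Omega(\lambda)$, and contains a large complete bipartite graph.

By thinness, we can choose $U_0,V_0,U_1,V_1,\dotsc,U_{k+1},V_{k+1}$ alternately from its two sides, with none spanned by its predecessors. By (i), applied with $V_0$ and $V_1$, every $U_i$ belongs to $\cN(U_0)$. So in $M/U_0$ the other chosen cells span independent points, and each line spanned by $U_i$ and $V_{i'}$, with $i,i'\ge1$, is round.

For each $i\ge1$, contract a third point of the line spanned by $U_i$ and $V_i$. Now $U_1,\dotsc,U_{k+1}$ still span independent points, and every two of them span a round line. The flat that they all span is round. Indeed, if two proper subflats covered it, then one would omit some $U_i$ and the other some $U_{i'}$ with $i'\ne i$, and neither would contain the line through $U_i$ and $U_{i'}$. This contradicts $M\in\cR_{k+1}$.
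\end{proof}

\begin{lemma}\label{jone}
We do not have $j=1$.
\end{lemma}
\begin{proof}
Suppose that $j=1$. Clean the family in (\ref{many}), and choose a nonloop from each cell that is used. This gives a set $X$ of size $\Theta(\lambda r)$ such that $M|X$ is simple and each of its elements lies in $\Omega(\lambda)$ triangles of $M|X$. An \emph{$S$-chain} is a sequence of flats $\cl(\varnothing)=H_0\subset H_1\subset\dotsb\subset H_m$ of $M$ such that $|X\cap(H_i-H_{i-1})|\le S$ for each $i\ge1$.

\begin{claim}\label{chain}
There is a constant $c$, independent of $S$, such that for each fixed $S$ every $S$-chain satisfies $|X\cap H_m|\le cr$.
\end{claim}
\begin{proof}[Proof of claim:]
Put $H_{m+1}=E(M)$, and partition $X$ into the \emph{layers} $X_i=X\cap(H_i-H_{i-1})$ for $1\le i\le m+1$. A triangle that is not within one layer has two elements in some $X_i$ and its third in $H_{i-1}$. By Lemma~\ref{crossing}, there are $\sum_iO(|X_i|)=O(\lambda r)$ such triangles. Each element of $X\cap H_m$ lies in at most $S^2$ triangles within its own layer, and so lies in $\Omega(\lambda)$ others once $\lambda$ is large.
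\end{proof}

We will contradict this by contracting small parallel classes one at a time. Fix a large integer $h$. Put $s_0=1$ and $s_i=(2hs_{i-1})^2$ for $1\le i\le h$, and let $S=8s_h$ and $\eps=1/(hs_h)$. Define
\[g(t)=\frac1h\sum_{i=1}^h\min(t,s_i).\]
In a contraction-minor $N$ of $M$, the \emph{size} $x(A)$ of a $1$-cell $A$ is the number of elements of $X\cap A$ that are nonloops of $N$. Give each $1$-cell $A$ the weight $g(x(A))$, and each other cell $A$ the weight $s_h\Delta^{r_N(A)-1}$. Let $\Psi(N)$ be the total weight. Since $g(1)=1$, we have $\Psi(M)\ge|X|$.

Choose an $S$-chain, with $m$ as large as possible, such that
\begin{equation}\label{potential}
\Psi(M/H_m)\ge|X|-\frac{|X|}{2cr}\,|X\cap H_m|.
\end{equation}
Let $N=M/H_m$. By \ref{chain}, $\Psi(N)\ge|X|/2$. Take $\cZ$ from Lemma~\ref{fewedges}, and let $\cE$ be the family of $1$-cells of $N$ outside $\cZ$ whose size is between $1$ and $S$.

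The cells of rank at least $2$ have total weight $O(s_hr)\le|X|/16$. The $1$-cells in $\cZ$ have total weight at most $s_h\eps\lambda r\le|X|/16$, as $h$ is large. The $1$-cells of size greater than $S$ have total weight at most $s_h|X|/S=|X|/8$. Since $g(t)\le t$, it follows that
\begin{equation}\label{eligible}
\sum_{A\in\cE}x(A)\ge|X|/4.
\end{equation}

Let $\cQ_i$ be the family of $1$-cells of $N$ of size greater than $s_i/\Delta$.

\begin{claim}\label{heavy}
For $1\le i\le h$, there are $O(\lambda^2r/\sqrt{s_i})$ $1$-triangles of $N$ with a member in $\cQ_i$.
\end{claim}
\begin{proof}[Proof of claim:]
Let $\alpha=\lambda/\sqrt{s_i}\ge1$, and let $F$ be a flat of $N$ of largest rank among those containing at least $\alpha\,r_N(F)$ members of $\cQ_i$. Since $|\cQ_i|=O(\lambda r/s_i)$, we have $r_N(F)=O(r/\sqrt{s_i})$. By the choice of $F$, any family $\cA$ of members of $\cQ_i$ not contained in $F$ satisfies $|\cA|\le\alpha\,r_N(\cA)$. By Lemma~\ref{triangles}, these cells lie in $O(\alpha\lambda r)$ $1$-triangles. By Lemmas~\ref{triangles} and~\ref{crit}(\ref{c2}), there are $O(\lambda^2r_N(F))$ $1$-triangles within $F$. By Lemma~\ref{crossing}, there are $O(\lambda r)$ with exactly one member in $F$.
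\end{proof}

\begin{claim}\label{total}
$\sum_{A\in\cE}\big(\Psi(N)-\Psi(N/A)\big)\le O(\lambda|X|/h)$.
\end{claim}
\begin{proof}[Proof of claim:]
Apply Lemma~\ref{loss} to each $A\in\cE$. The weights of the cells $A$ themselves sum to at most $|X|$. Families of types (\ref{l1}) and (\ref{l2}) lose no weight. A family of type (\ref{l4}) loses $O(s_h)$, so these families lose $O(s_h\eps\lambda^2r)=O(\lambda|X|/h)$ in all.

Consider a family $B_1,\dotsc,B_l$ of type (\ref{l3}), with sizes $t_1\ge\dotsb\ge t_l$. It loses at most $\sum_ug(t_u)-g(\sum_ut_u)$. The $i$th term of $g$ contributes nothing to this if $\Delta t_1\le s_i$, and otherwise contributes at most $\frac1h\sum_{u\ge2}\min(t_u,s_i)$. As the $s_i$ at least double, the sum of $\min(t_u,s_i)$ over those $i$ with $s_{i-1}\le t_u$ is at most $3t_u$. For every other $i$, we have $\min(t_u,s_i)\le s_{i-1}$. So the loss is at most
\[\frac1h\sum_{u\ge2}\Big(3t_u+\sum_{i:\,B_1\in\cQ_i}s_{i-1}\Big).\]
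Charge the $u$th summand to the $1$-triangle $\{A,B_1,B_u\}$. Each $1$-triangle is charged at most three times.

For $t\ge1$, let $n_t$ be the number of $1$-cells of size at least $t$. By Lemmas~\ref{triangles} and~\ref{crit}(\ref{c2}), there are $O(\lambda n_t)$ $1$-triangles with two members of size at least $t$. The terms $3t_u$ therefore sum to $O(\lambda\sum_tn_t)=O(\lambda|X|)$. By \ref{heavy}, the other terms sum to
\[O\Big(\lambda^2r\sum_{i=1}^h\frac{s_{i-1}}{\sqrt{s_i}}\Big)=O(\lambda|X|).\]
Dividing by $h$ gives the claim.
\end{proof}

By (\ref{eligible}) and \ref{total}, some $A\in\cE$ satisfies $\Psi(N)-\Psi(N/A)\le O(\lambda/h)\,x(A)$. For large $h$, this is at most $|X|x(A)/(2cr)$. The flat $A$ contains the set $H_m$ of loops of $N$, and setting $H_{m+1}=A$ gives a longer $S$-chain satisfying (\ref{potential}). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainlin}]
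Lemmas~\ref{jbig} and~\ref{jone} complete the induction, so $\cR_n$ is linear for every $n>a$. By Theorem~\ref{gkthm}, if $n$ is large enough, then $\cR_n$ contains every matroid in $\cU(a,b)$ with no $M(K_t)$- or $B(K_t)$-minor. Finally, $\tau_a\le\kappa$ in positive rank.
\end{proof}

\section{Quadratic Density}

We now take $\gamma=2$, and give two operations that preserve the failure of a class to be quadratic.

\begin{lemma}\label{quadtriangles}
If a saturated class $\cC$ is not quadratic, then its critical matroid $M$ has $\Omega(\lambda^2r^3)$ $j$-triangles.
\end{lemma}
\begin{proof}
By Lemma~\ref{crit}, it suffices to show that the average degree of $\Gamma(M)$ is $o(\lambda r)$ as $\lambda\to\infty$. Let $e(\rho)$ be the largest ratio of edges to vertices in a subgraph of $\Gamma(M)$ whose vertex set has rank at most $\rho$, or zero if there is no such subgraph. We first show that $e(\rho)=O(\lambda\rho)$ for $\rho<r$. This is clear from thinness if $\rho<4a$.

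Let $\cK$ be a set of vertices of rank $\rho$, where $4a\le\rho<r$, and let $C$ be a basis of $M/\bigcup\cK$. Then $M/C$ has rank $\rho$, so has at most $\lambda\rho^2$ cells of rank at least $j$. If $L$ is the label of an edge $AB$ with $A,B\in\cK$, then
\[r_{M/C}(L)\ge r_{M/C}(L\cup A\cup B)-1\ge r_M(A\cup B)-1\ge j.\]
So $L$ lies in one of these cells, which identifies $A$ and $B$ in $M/C$. Apply Lemma~\ref{sample} in $M/C$ with $m=\lfloor\rho/(4a)\rfloor$. It partitions $\cK$ into parts of rank at most $\rho/2$, with $O(\lambda\rho|\cK|)$ edges between parts. Ranks within $\bigcup\cK$ are the same in $M$ and $M/C$. Hence $e(\rho)\le O(\lambda\rho)+e(\rho/2)$, and so $e(\rho)=O(\lambda\rho)$.

Now apply Lemma~\ref{sample} in $M$ to all of $\Gamma(M)$, using the $O(r^2)$ cells of rank greater than $j$ and $m=\lfloor r/\sqrt\lambda\rfloor$. The parts have rank at most $a(m+1)<r$, so the average degree is
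\[O\big(r^2/(m+1)+\lambda(m+1)\big)=O(\sqrt\lambda\,r+\lambda)=o(\lambda r).\qedhere\]
\end{proof}

\begin{lemma}\label{partialstep}
If $\cC$ is saturated and $\partial\cC$ is quadratic, then $\cC$ is quadratic.
\end{lemma}
\begin{proof}
Suppose not, and let $M$ be critical. Let $\cY$ be a family of $y\ge2$ $j$-cells, and let $F$ be a minimal flat containing more than half of them. Since $F$ contains two cells, it is not thick, and so is the union of at most $d$ proper subflats. One of these, say $H$, contains $\theta y$ members of $\cY$, where $\frac1{2d}\le\theta\le\frac12$.

A $j$-triangle in $\cY$ has zero, one or three members contained in $H$. By Lemma~\ref{crossing}, there are $O(y^{3/2})$ with exactly one. Since
\[\theta^{3/2}+(1-\theta)^{3/2}\le\big(1-\tfrac1{2d}\big)^{1/2}<1,\]
induction on $y$ shows that $\cY$ contains $O(y^{3/2})$ $j$-triangles. So $M$ has $O(\lambda^{3/2}r^3)$ $j$-triangles, contradicting Lemma~\ref{quadtriangles}.
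\end{proof}

The second operation produces minors that are not frame matroids. Our obstruction is a spike; spikes are played off against a spanning clique in a similar way by Geelen, Nelson and Walsh \cite{gnw}.

\begin{lemma}\label{spike}
Let $N$ be a matroid.
\begin{enumerate}
\item\label{s1} If $Q$ is a circuit of $N$ and $e\in E(N)$, then $Q$ contains a circuit of $N/e$ with at least $|Q|/2$ elements.
\item\label{s2} Let $Q$ be a circuit of $N/v$ with $|Q|\ge5$. If each element of $Q$ lies in a triangle of $N$ with $v$, then $N$ is not a frame matroid.
\end{enumerate}
\end{lemma}
\begin{proof}
The matroid $(N/e)|Q$ has no coloops and has corank at most $2$, so $Q$ is the union of at most two of its circuits. This gives (\ref{s1}).

For (\ref{s2}), suppose that $N$ is a frame matroid. By extending it, we may assume that it is framed by a basis $B$. The \emph{support} of an element is the smallest subset of $B$ that spans it. Let $V$ be the support of $v$, and let $\{v,x,y\}$ be a triangle with $x\in Q$. If the support of $x$ consists of two elements outside $V$, then $y$ has the same support, which therefore spans $v$; this is impossible. So in $N/V$ each element of $Q$ is spanned by at most one element of the basis $B-V$. Hence $Q$ contains no circuit of $N/V$ with more than two elements. But $N/V$ is obtained from $N/v$ by contracting at most one element, contradicting (\ref{s1}).
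\end{proof}

Put $m_0=5\cdot2^a$ and $\rho_0=2a+2(a+1)m_0$. For a saturated class $\cC$, let $\sigma\cC$ be the class of all restrictions of matroids $N|F$, where $N\in\cC$ and $F$ is a flat such that $N/F$ has rank at most $\rho_0$ and is not a frame matroid. Contracting or extending inside $F$ changes $N/F$ only by loops, so $\sigma\cC$ is saturated.

\begin{lemma}\label{sigmastep}
If $\cC$ is saturated and $\sigma\cC$ is quadratic, then $\cC$ is quadratic.
\end{lemma}
\begin{proof}
Suppose not, and let $M$ be critical. It has $O(\lambda r^2)$ $j$-cells and $\Omega(\lambda^2r^3)$ $j$-triangles. Cleaning as before leaves a nonempty family of $j$-triangles in which every cell used lies in $\Omega(\lambda r)$ triangles. More than $\Delta$ cells are used, so we can choose $A_1,\dotsc,A_l$ among them, with $l\le a+1$, whose union $Y$ satisfies $a<r(Y)\le2a$.

Call the closure of a $j$-triangle containing $A_i$ a \emph{page} of $A_i$, and let $E_i$ be the union of these pages. Each page is round and has rank at most $1$ in $M/Y$. The set $E_i$ contains $\Omega(\lambda r)$ cells that each lie in a page, while a flat of $M/Y$ of rank at most $a$ contains at most $\Delta$ cells of $M$. Hence $\tau_a((M/Y)|E_i)=\Omega(\lambda r)$. By Theorem~\ref{mainlin}, $(M/Y)|E_i$ has an $M(K_{m_0})$- or $B(K_{m_0})$-minor, and so has a circuit with at least $m_0$ elements.

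Let $C$ be a maximal independent set of $M/Y$ such that each $E_i$ contains a circuit $Q_i$ of $M/(Y\cup C)$ with $|Q_i|\ge m_0$. Those $Q_i$ with fewer than $2m_0$ elements span $M/(Y\cup C)$, since by Lemma~\ref{spike}(\ref{s1}) any element outside their span could be added to $C$. So $r(M/C)\le\rho_0$, and $M/C$ has at most $d^{\rho_0}$ cells. One of them, say $F$, contains $\Omega(\lambda r^2)$ $j$-cells of $M$. Note that $F$ is a flat of $M$ containing $C$.

Since $r_{M/C}(F)\le a<r_{M/C}(Y)$, there is some $i$ and some $v\in A_i-F$. By Lemma~\ref{spike}(\ref{s1}), $Q_i$ contains a circuit $Q$ of $M/(F\cup Y)$ with $|Q|\ge5$. Extend $\{v\}$ to a basis $I\cup\{v\}$ of $Y$ in $M/F$, where $v\notin I$, and let $N=M/(F\cup I)$. Then $N/v=M/(F\cup Y)$. Each element of $Q$ lies in a page of $A_i$, and in $N$ that page is a round set of rank $2$ containing $v$. By Lemma~\ref{spike}(\ref{s2}), $N$ is not a frame matroid, and so neither is $M/F$. Thus $M|F\in\sigma\cC$. But $M|F$ has $\Omega(\lambda r^2)$ cells, a contradiction.
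\end{proof}

\section{The Main Result}

Adapting the stacks of \cite{part2}, we define a \emph{stack of height $h$} in a matroid $N$ to be a sequence of sets $F_0\subseteq F_1\subseteq\dotsb\subseteq F_h$ such that $r(F_0)=0$ and none of the \emph{pieces} $(N|F_i)/F_{i-1}$ is a frame matroid. The \emph{rank} of the stack is $r(F_h)$.

\begin{lemma}\label{roundstack}
Suppose that $\cP$ is not quadratic, and let $h\ge1$. Then $\cP$ contains round matroids of arbitrarily large rank that have a stack of height $h$ and rank at most $h\rho_0$.
\end{lemma}
\begin{proof}
Let $\rho=h\rho_0$ and let $R>4^\rho$. By Lemmas~\ref{partialstep} and~\ref{sigmastep}, the class $\sigma^h\partial^R\cP$ is not quadratic, and in particular is nonempty. In the definitions of $\partial$ and $\sigma$, we can make the restriction span $H$ or $F$ by contracting a subset of that flat skew to the restriction. Unwinding these definitions, and taking closures at each stage, gives a matroid $N\in\cP$ with flats
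\[F_0\subset\dotsb\subset F_h=H_0\subset H_1\subset\dotsb\subset H_R=E(N)\]
of the following kind. Each $(N|F_i)/F_{i-1}$ has rank at most $\rho_0$ and is not a frame matroid. Each $H_{i-1}$ is a hyperplane of $N|H_i$, and $H_i-H_{i-1}$ spans $H_i$. After contracting $F_0$, the sets $F_i$ form a stack of rank at most $\rho$.

Suppose that $H_0$ is not round, so is the union of two hyperplanes $G$ and $G'$ of $N|H_0$. The elements of $H_1-H_0$ span the rank-$2$ matroid $(N|H_1)/G$, so fall into at least two parallel classes of $N/G$. The same holds for $G'$. Hence there are $e,f\in H_1-H_0$ that are parallel in neither $N/G$ nor $N/G'$. In $N/e$, the restriction to $H_0$ is unchanged, $H_0$ spans $H_1$, and $f$ is spanned by neither $G$ nor $G'$. Replace $N$ by $N/e$, and replace the sequence $H_0,H_1,\dotsc$ by $H_1,H_2,\dotsc$. This preserves the stack and the rank of the first flat in the sequence.

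The elements $f$ obtained by repeating this step form a sequence as in Lemma~\ref{roundfacts}(\ref{r2}), in a flat of rank at most $\rho$. So the first flat becomes round after fewer than $4^\rho$ steps. By Lemma~\ref{roundfacts}(\ref{r1}), all the later flats are then round. Thus $N$ is round, and $r(N)\ge R-4^\rho$.
\end{proof}

In the next proof, the way in which a dense set is made skew to part of the stack, and roundness is then exploited, follows \cite{part2}.

\begin{proof}[Proof of Theorem~\ref{mainquad}]
We may assume that $n>a$, and it suffices to show that $\cP$ is quadratic. Suppose not. The members of $\cP$ have no $U_{b,2b}$-minor; let $p$ be given by Theorem~\ref{structure} with $s=b$. Put $h=(a+1)(p+1)$ and $\rho=h\rho_0$, and let $m$ be a sufficiently large integer.

By Lemma~\ref{roundstack} and Theorem~\ref{gkthm}, there is a round matroid $N\in\cP$ with a stack $F_0,\dotsc,F_h$ of rank at most $\rho$ such that $N/F_h$ has an $M(K_m)$- or $B(K_m)$-minor. By contracting a set skew to $F_h$, we may assume that this minor is a spanning restriction of $N/F_h$. Then $r(N)\le\rho+m$ and $\tau_a(N)=\Omega(m^2)$.

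Let $B$ be a basis of $N/F_h$. The matroid $N/B$ has at most $d^\rho$ cells, so one of them, say $X$, satisfies $\tau_a(N|X)\ge d^{-\rho}\tau_a(N)$. Since $B\subseteq X$, we have $\sqcap_N(X,F_h)=r_{N/B}(X)\le a$. The sequence $\sqcap_N(X,F_i)$ is nondecreasing, so $\sqcap_N(X,F_i)=\sqcap_N(X,F_{i+p+1})$ for some $i$. In $N/F_i$, the sets $F_i,\dotsc,F_{i+p+1}$ form a stack of height $p+1$, and $F_{i+p+1}$ is skew to $X$.

A subset of $X$ of rank at most $a$ in $N/F_i$ has rank at most $2a$ in $N$, so is covered by at most $d^{2a}$ cells of the restriction to it. Hence $(N/F_i)|X$ has $a$-covering number $\Omega_\rho(m^2)$ and rank at most $\rho+m$. As $m$ is large, Theorem~\ref{mainlin} shows that it has a framed clique of rank greater than $\rho$ as a minor. By contracting a subset of $X$, we obtain a round matroid in $\cP$ with a stack of height $p+1$ and rank at most $\rho$, and with a framed clique restriction of rank greater than $\rho$.

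While some element is spanned by neither the stack nor the clique, contract it. This preserves both restrictions, and preserves roundness. At the end their closures cover the ground set, so one of them is spanning. By comparing ranks, it is the clique. By Theorem~\ref{structure}, the resulting matroid can be turned into a frame matroid by at most $p$ elementary lifts and projections.

Consider one of these operations, passing between $M^+\backslash e$ and $M^+/e$. The piece determined by consecutive sets $F\subseteq F'$ of the stack is the same in both matroids unless $e\in\cl_{M^+}(F')-\cl_{M^+}(F)$. So each operation alters at most one of the $p+1$ pieces. Some piece is therefore a minor of a frame matroid, a contradiction.
\end{proof}

It remains to assemble the three bounds.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that (\ref{m4}) fails, so that $\cM\subseteq\cU(a,b)$ for some $b>a$. If $\cM$ contains projective geometries of arbitrarily large rank, then $\tau_a$ has no polynomial bound on $\cM$, and Theorem~\ref{expthm} gives (\ref{m3}). Otherwise Theorem~\ref{mainquad} gives the bound in (\ref{m2}), so (\ref{m2}) holds if $\cM$ contains all graphic or all bicircular matroids. Every graphic matroid is a minor of some $M(K_t)$, and every bicircular matroid is a minor of some $B(K_t)$. So in the remaining case there is an integer $t$ such that $\cM$ contains neither $M(K_t)$ nor $B(K_t)$, and Theorem~\ref{mainlin} gives (\ref{m1}).
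\end{proof}

\end{document}
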